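\documentclass[11pt]{article}

\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\setlist{nosep}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ord}{\operatorname{ord}}

\title{Perfect powers in Lucas sequences with varying trace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Peth\H{o} and Shorey--Stewart proved that a Lucas sequence $U_n(P,Q)$ contains only finitely many perfect powers. We show that this remains true when $P$ is an unknown: for fixed $Q$, the equation $|U_n(P,Q)|=y^q$ has only finitely many solutions $(P,n,y,q)$ with $n\ge3$. The result is effective for $Q=\pm1$. We also prove that the Nagell--Ljunggren equation $(x^n-1)/(x-1)=y^q$ has only finitely many solutions with $x$ in any given square class. The exponent is bounded by an interpolation determinant in which two logarithms are treated on different scales, and the remaining exponents are handled by a variant of Roth's method.
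\end{abstract}

\section{Introduction}

This paper concerns perfect powers in Lucas sequences. Let $P,Q$ be coprime nonzero integers, and let $\rho,\rho'$ be the roots of $X^2-PX+Q$. We call $(P,Q)$ \emph{admissible} if $\rho/\rho'$ is not a root of unity. For such a pair we put
\[
U_n=U_n(P,Q)=\frac{\rho^n-\rho'^n}{\rho-\rho'},\qquad V_n=\rho^n+\rho'^n,
\]
and we consider the equation
\begin{equation}\label{eq:main}
|U_n(P,Q)|=y^q,\qquad n\ge3,\quad y\ge2,\quad q\ge2.
\end{equation}
The index $n=2$ is left out because $U_2=P$.

For a single sequence, \eqref{eq:main} has finitely many solutions \cite{Petho,ShoreyStewart}. The known bounds grow with $P$, so they do not exclude that infinitely many of the sequences with a given $Q$ contain a perfect power. For $Q=-1$, this is the question of whether the Fibonacci polynomials $F_n(x)=U_n(x,-1)$ with $n\ge3$, taken all together, assume infinitely many perfect power values at integers. As far as we know, it had been answered only for squares. We answer it for all exponents and every $Q$.

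\begin{theorem}\label{thm:main}
Let $Q$ be a nonzero integer. Equation~\eqref{eq:main} has only finitely many solutions $(P,n,y,q)$ with $(P,Q)$ admissible. If $Q=\pm1$, then $|P|$, $n$, $y$ and $q$ are bounded by an effectively computable absolute constant.
\end{theorem}

One consequence extends to all exponents, up to finitely many exceptions, the uniqueness theorem of Chen and Voutier \cite{ChenVoutier} for $x^2+1=Dy^4$.

\begin{corollary}\label{cor:pell}
Outside an effectively bounded finite set of pairs $(D,q)$ with $D,q\ge2$, the equation $x^2-Dy^{2q}=-1$ has at most one solution in positive integers.
\end{corollary}

The method also applies to the Nagell--Ljunggren equation
\begin{equation}\label{eq:NL}
\frac{x^n-1}{x-1}=y^q,\qquad |x|,|y|\ge2,\quad n\ge3,\quad q\ge2,
\end{equation}
whose left-hand side is $U_n(x+1,x)$. This equation is conjectured to have finitely many solutions.

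\begin{theorem}\label{thm:NL}
Let $a$ be a nonzero integer. Equation~\eqref{eq:NL} has only finitely many solutions $(x,n,y,q)$ in which $x=az^2$ for an integer $z$.
\end{theorem}

Our proofs of Theorem~\ref{thm:NL}, and of Theorem~\ref{thm:main} for $|Q|>1$, are ineffective. They give no uniformity in $a$ or $Q$.

We now describe the argument. Write
\[
\psi(T)=\frac{1+T}{1-T}.
\]
A term of odd index splits into two factors over the fixed field $K=\Q(\sqrt Q)$, or $K=\Q(\sqrt a)$ in the case of \eqref{eq:NL}. Taking the quotient of these factors turns a solution into a relation
\begin{equation}\label{eq:relation}
\psi(T)\psi(W)=\gamma y^N,\qquad T,W,y\in K,
\end{equation}
with a new $y$. Here $N$ is $2q$ or $q$, and $\gamma$ lies in a fixed finitely generated group. The numbers $T$ and $W$ are about as small as their heights allow, and $W$ has much larger height than $T$. When $K$ is quadratic, conjugation inverts $\psi(T)$ and $\psi(W)$, so these numbers are close to $1$ under both embeddings. Lombardo \cite{Lombardo} exploits this property of elements of norm one to sharpen the arithmetic estimates for $a^2-D=b^p$, and we need it in Section~\ref{sec:roth}.

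The first task is to bound $q$. General estimates for linear forms in logarithms give a bound that grows with the height of $\psi(T)$. The refinements for numbers close to $1$, which go back to Shorey \cite{Shorey}, require all the logarithms to be small, and those coming from $\gamma$ and from $2\pi i$ are not. We use a linear form in three logarithms and one of Laurent's interpolation determinants \cite{Laurent}, in the general setting of \cite{MignotteVoutier}. The two additive variables receive very different degrees, so that the smallness of $\log\psi(T)$ compensates for its height.

The second task is to treat a fixed $N$. Then $y$ is a good approximation to $(\psi(T)/\gamma)^{1/N}$. Roth's theorem does not apply, since this number varies and does not stay in a fixed field. We run Roth's method with $T$ and $W$ both as variables, and count the vanishing conditions by a filtration argument in the manner of Faltings and W\"ustholz \cite{FW}. This succeeds for $N>9/2$, and for $N>9/4$ if $W$ is a power of $T$ up to sign. When $Q=\pm1$, one solution is enough to reach a contradiction, as in Bombieri's Thue--Siegel principle \cite{Bombieri}, and the argument is effective. Corvaja and Zannier \cite{CZ} combine Pad\'e approximation with Roth-type theorems in a related situation, in which the small quantities are powers of $2$.

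\subsection{Known results}

Equation~\eqref{eq:main} has been solved for a number of individual sequences, among them the Pell numbers \cite{Cohn} and the Fibonacci numbers \cite{BMS}; see also \cite{BennettPell,SillimanVogt}. The squares in the sequences with $Q=\pm1$ were determined in \cite{MignottePetho,NakamulaPetho}. Equation~\eqref{eq:NL} with $x$ a square was treated by Saradha and Shorey \cite{SaradhaShorey}, and it has no solutions by \cite{BMRS,BennettThue}. That case, like the case $Q=1$ of \eqref{eq:main} with $n$ odd, leads to binomial Thue equations over $\Q$ that are accessible to the hypergeometric method. The difficulty in our theorems lies in the case $K\ne\Q$, where $y$ in \eqref{eq:relation} need not be close to $1$.

We shall use the following three results.

\begin{theorem}[Peth\H{o} \cite{Petho}, Shorey--Stewart \cite{ShoreyStewart}]\label{thm:PSS}
For an admissible pair $(P,Q)$, the solutions $(n,y,q)$ of \eqref{eq:main} are effectively bounded in terms of $P$ and $Q$.
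\end{theorem}

\begin{theorem}[see {\cite[Chapters 6--10]{ST}}]\label{thm:super}
Let $f\in\Z[X]$ have degree at least $2$ and no multiple root, and let $\mathcal P$ be a finite set of primes. Suppose that $f(x)=sy^q$ in integers, where $s\neq0$ has all its prime factors in $\mathcal P$, $q\ge2$, and $(\deg f,q)\ne(2,2)$. Then $|x|$ is effectively bounded in terms of $f$ and $\mathcal P$.
\end{theorem}

\begin{theorem}[Ribenboim--McDaniel \cite{RM}, Ljunggren \cite{Ljunggren}]\label{thm:squares}
If $P>0$ and $Q$ are odd and coprime, $P^2>4Q$, and $U_n(P,Q)$ is a square, then $n\le12$. Equation~\eqref{eq:NL} with $q=2$ implies $(x,n)=(3,5)$ or $(7,4)$.
\end{theorem}

\subsection{Structure of the paper}

Section~\ref{sec:reduction} derives \eqref{eq:relation} from the two equations. Section~\ref{sec:prelim} collects standard tools and proves a zero estimate. The exponent is bounded in Section~\ref{sec:det}, and fixed exponents are treated in Section~\ref{sec:roth}. Both of these sections work over an arbitrary number field. The main results are deduced in Section~\ref{sec:applications}.

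\paragraph{Conventions.}
Number fields are subfields of $\CC$, and $\sigma$ runs over their complex embeddings. We write $h$ for the absolute logarithmic height. The height of a polynomial is the projective height of its coefficients, and its length is the sum of their absolute values. Note that $|h(\psi(T))-h(T)|\le\log2$. All implied constants are effective.

\section{Factorisations and separated pairs}\label{sec:reduction}

Since $U_n(-P,Q)=\pm U_n(P,Q)$, we assume $P>0$. It is enough to bound $P$ (or $x$) and $n$, so we also assume that $q$ is prime. Throughout, $m$ denotes the odd part of $n$.

\subsection{Reduction to large odd indices}

For $j\geq1$, the term $U_j$ is coprime to $Q$ and to $U_{j+1}$, and
\begin{equation}\label{eq:identities}
U_{2j}=U_jV_j,\qquad U_{3j}=U_j(V_j^2-Q^j),\qquad V_j^2-(P^2-4Q)U_j^2=4Q^j.
\end{equation}
Reducing the recurrence modulo $2$ shows that a term $U_j$ of odd index is even only if $P,Q$ are odd and $3\mid j$.

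\begin{lemma}\label{lem:odd}
If $|U_n|$ is a $q$-th power and $n/j$ is a power of $2$, then $U_j=\pm2^cw^q$ for some integers $c\geq0$ and $w\ge1$.
\end{lemma}
\begin{proof}
By \eqref{eq:identities}, an odd prime dividing $U_j$ does not divide $V_j$, so it has the same valuation in $U_j$ and $U_{2j}$. Repeating this, it has the same valuation in $U_j$ and $U_n$.
\end{proof}

\begin{lemma}\label{lem:bounded-m}
In a solution of \eqref{eq:main}, $P$ is effectively bounded in terms of $m$ and $Q$. In a solution of \eqref{eq:NL} with $q$ odd, $|x|$ is bounded in terms of $m$.
\end{lemma}
\begin{proof}
Let $j=\min(n,4m)$, so that $3\le j\le4m$ and $n/j$ is a power of $2$. The polynomial $U_j(X,Q)$ has the $j-1$ distinct roots $2\sqrt Q\cos(k\pi/j)$, $0<k<j$. Lemma~\ref{lem:odd} and Theorem~\ref{thm:super} bound $P$ unless $(j,q)=(3,2)$. In that case $n=3$ and $P^2-Q=\pm y^2$, which also bounds $P$. For \eqref{eq:NL}, argue in the same way with $(X^j-1)/(X-1)$.
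\end{proof}

\subsection{Two numbers close to $1$}

\begin{definition}
Let $K$ be a number field and let $C\ge5$. Let $T,W\in K$, and put $u=h(T)$ and $v=h(W)$. The pair $(T,W)$ is \emph{$C$-separated} if $u\ge C$, $v\ge Cu$, and
\[
|\sigma T|\le e^{-(1-1/C)u},\qquad |\sigma W|\le e^{-(1-1/C)v}\qquad\text{for every }\sigma.
\]
\end{definition}

The condition becomes stronger as $C$ increases.

\begin{lemma}\label{lem:lucas}
Let $m=2j+1\geq3$, $\omega=\sqrt Q$ and $K=\Q(\omega)$. Put
\[
L_\pm=U_{j+1}\pm\omega U_j,\qquad T=\frac{2\omega}{P},\qquad W=-\frac{2\omega^m}{V_m}.
\]
Then $L_+L_-=U_m$, and every prime ideal dividing both $L_+$ and $L_-$ divides $2$. If $P$ and $m$ exceed an effective bound depending on $C$ and $Q$, then $(T,W)$ is $C$-separated and
\[
\psi(T)\psi(W)=(L_+/L_-)^2.
\]
\end{lemma}
\begin{proof}
Write $\rho=A^2$ and $\rho'=B^2$ with $AB=\omega$. Then $L_\pm=(A^m\mp B^m)/(A\mp B)$. This gives $L_+L_-=U_m$ and
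\[
V_m\mp2\omega^m=(P\mp2\omega)L_\pm^2.
\]
Dividing one of these two identities by the other gives the formula for $\psi(T)\psi(W)$. A common prime divisor of $L_+$ and $L_-$ divides $2U_{j+1}$ and $2\omega U_j$, hence divides $2$.

For large $P$, the roots are $P+O(1)$ and $O(1/P)$, with constants depending on $Q$. Thus $\log V_m=m(\log P+O(1))$. It follows that $h(T)$ and $-\log|\sigma T|$ are both $\log P+O(1)$, while $h(W)$ and $-\log|\sigma W|$ are both $m(\log P+O(1))$.
\end{proof}

\begin{lemma}\label{lem:repunit}
Let $m$ be odd, $x=az^2$ with $|x|\geq2$, $X=z\sqrt a$ and $K=\Q(\sqrt a)$. Put
\[
L_\pm=\frac{X^m\mp1}{X\mp1},\qquad T=\frac1X,\qquad W=-T^m.
\]
Then $L_\pm$ are algebraic integers with product $(x^m-1)/(x-1)$, every prime ideal dividing both divides $2$, and $\psi(T)\psi(W)=L_+/L_-$. The pair $(T,W)$ is $C$-separated if $m\ge C$ and $\log|x|\ge2C$.
\end{lemma}
\begin{proof}
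The identities are immediate, and $(X+1)L_--(X-1)L_+=2$. Moreover, $h(T)=-\log|\sigma T|=\frac12\log|x|$ for every $\sigma$.
\end{proof}

For either field $K$, fix a finite set $\mathcal S$ of prime ideals that contains those above $2$ and for which the ring of $\mathcal S$-integers is principal. Let $\Gamma$ be the group of $\mathcal S$-units. In both lemmas, $L_+$ and $L_-$ are coprime in this ring. For a solution of \eqref{eq:main} or \eqref{eq:NL}, Lemma~\ref{lem:odd} and unique factorisation therefore give
\begin{equation}\label{eq:descent}
L_+/L_-\in\Gamma\,(K^*)^q.
\end{equation}

\section{Diophantine preliminaries}\label{sec:prelim}

\subsection{Standard estimates}

Let $K$ have degree $d$, and let $\xi_1,\dots,\xi_k\in K^*$. Suppose that $\Phi\in\Z[X_1,\dots,X_k]$ has length at most $L$ and partial degrees at most $n_i$, and that $\Phi(\xi)\ne0$. Liouville's inequality states that
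\begin{equation}\label{eq:liouville}
\log|\Phi(\xi)|\ge-(d-1)\log L-d\sum_in_ih(\xi_i).
\end{equation}
If the $b_i$ are integers with $|b_i|\le B$, where $B\ge3$, and $\prod\xi_i^{b_i}\ne1$, then by \cite{Matveev}
\begin{equation}\label{eq:baker}
\log\Bigl|\prod_i\xi_i^{b_i}-1\Bigr|\ge-c(k,d)\,\log B\,\prod_i\max(1,h(\xi_i)),
\end{equation}
where $c(k,d)$ is effective.

The \emph{index} of a nonzero polynomial or power series at $\xi$, with respect to weights $(d_1,\dots,d_k)$, is the least value of $\sum j_i/d_i$ over the monomials $\prod(X_i-\xi_i)^{j_i}$ that occur in its expansion at $\xi$.

\begin{lemma}[Roth's lemma {\cite[Lemma 6.3.7]{BG}}]\label{lem:roth}
Let $G\in\overline\Q[X_1,\dots,X_k]$ be nonzero, with partial degrees at most $d_1,\dots,d_k$, where $d_i\geq1$. Let $\xi\in\overline\Q^k$ and $0<\varsigma\le1/2$. Suppose that $d_{i+1}\le\varsigma d_i$ for $i<k$ and that
\[
\min_id_ih(\xi_i)\ge\varsigma^{-1}\bigl(h(G)+4kd_1\bigr).
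\]
Then the index of $G$ at $\xi$ with respect to $(d_1,\dots,d_k)$ is at most $2k\varsigma^{1/2^{k-1}}$.
\end{lemma}

\subsection{A zero estimate}

The proof of the next lemma begins with the usual elimination of the multiplicative variable by a translation.

\begin{lemma}\label{lem:rank}
Let $q$ be a prime, let $b$ be an integer prime to $q$, and let $\delta,\alpha,y\in\CC^*$ with $y\ne1$. Let $R_1,R_2,S,D_1,D_2$ be positive integers with $S\le q$ and
\begin{equation}\label{eq:rank}
(S-1)(R_1-2D_2)R_2>8D_1D_2+2D_1R_2+2D_2R_1.
\end{equation}
Consider the matrix with entries
\begin{equation}\label{eq:matrix}
\binom{z_1}{k_1}\binom{z_2}{k_2}\bigl(\delta^{r_1}\alpha^{r_2}y^s\bigr)^\ell,\qquad z_1=qr_1+bs,\quad z_2=qr_2+s.
\end{equation}
Its rows are indexed by $0\le k_i<D_i$ and $\ell\in\{0,1\}$, and its columns by $0\le r_i<R_i$ and $0\le s<S$. This matrix has rank $2D_1D_2$.
\end{lemma}
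\begin{proof}
A linear relation between the rows gives polynomials $F_0,F_1$, not both zero and of bidegree at most $(D_1,D_2)$, such that
\[
F_0(z)+\delta^{r_1}\alpha^{r_2}y^sF_1(z)=0
\]
for every column, where $z=(z_1,z_2)$. If one of them is zero, let $G$ be the other. Otherwise put
\[
G(z)=yF_0(z)F_1\bigl(z+(b,1)\bigr)-F_0\bigl(z+(b,1)\bigr)F_1(z).
\]
The top homogeneous part of this polynomial is $y-1$ times that of $F_0F_1$. In both cases $G$ is nonzero, has bidegree at most $(2D_1,2D_2)$, and vanishes at the points $z$ with $s\le S-2$.

For $0\le j\le2D_2$ let $G_j(z)=G(z_1+jq,z_2)$. All the $G_j$ vanish on the set $\Sigma$ of points with $s\le S-2$ and $r_1<R_1-2D_2$. Since $S\le q$ and $q\nmid b$, the coordinate $z_1$ determines $(r_1,s)$, and $z_2$ determines $(r_2,s)$. In particular, $\#\Sigma$ is the left-hand side of \eqref{eq:rank}.

Let $G_*$ be the greatest common divisor of the $G_j$. Suppose that an irreducible factor $f$ of $G_*$ involves both variables. The $2D_2+1$ polynomials $f(z_1-jq,z_2)$ all divide $G$. No two are proportional, since otherwise $f$ would be periodic in $z_1$. This contradicts $\deg_{z_2}G\le2D_2$. Hence $G_*=g_1(z_1)g_2(z_2)$, and $G_*$ vanishes at no more than $2D_1R_2+2D_2R_1$ points of $\Sigma$.

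The other points of $\Sigma$ are common zeros of the $G_j/G_*$. A general linear combination of these quotients is coprime to $G_0/G_*$. By B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$, there are at most $8D_1D_2$ common zeros. This contradicts \eqref{eq:rank}.
\end{proof}

\section{The interpolation determinant}\label{sec:det}

In this section we prove the following bound for the exponent.

\begin{proposition}\label{prop:large}
Let $K$ be a number field, $\mathcal S$ a finite set of prime ideals, and $\Gamma$ the group of $\mathcal S$-units. There are effective constants $C$ and $q_0$, depending only on $K$ and $\mathcal S$, with the following property. If $(T,W)$ is $C$-separated, $q$ is prime, and $\psi(T)\psi(W)\in\Gamma\,(K^*)^q$, then $q\le q_0$.
\end{proposition}

We assume that $q$ is large and derive a contradiction. Implied constants depend only on $K$ and $\mathcal S$. Put $d=[K:\Q]$, $\alpha=\psi(T)$ and $\beta=\psi(W)$. The principal logarithms satisfy
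\begin{equation}\label{eq:small}
|\log\alpha|\le3e^{-u/2},\qquad|\log\beta|\le3e^{-v/2}.
\end{equation}
We have $\beta\ne1$, and $\alpha\beta\ne1$ because $h(\beta)>h(\alpha)$. Fix generators $\gamma_1,\dots,\gamma_{g-1}$ of $\Gamma$, and put $\kappa=1/g$.

\subsection{Preliminary bounds}

\begin{lemma}\label{lem:sizes}
If $C$ is large enough, then $\alpha\beta\notin\Gamma$ and
\begin{equation}\label{eq:sizes}
\frac q{\log q}\ll u\ll\frac vq\log q.
\end{equation}
In particular, $v/q\gg q/\log^2q$.
\end{lemma}
\begin{proof}
Suppose that $\alpha\beta\in\Gamma$. Then $\alpha\beta=\prod\gamma_i^{b_i}$ with $|b_i|\ll v$. Applying \eqref{eq:baker} and \eqref{eq:small} to $\alpha\beta$ gives $u\ll\log v$. Applying them to $\beta=\alpha^{-1}\prod\gamma_i^{b_i}$ gives $v\ll u\log v$. Hence $v\ll1$, which is impossible for large $C$.

So $\alpha\beta$ has nonzero valuation at some prime outside $\mathcal S$. This valuation is a multiple of $q$, whence $v\gg q$. Write $\alpha\beta=y^q\prod\gamma_i^{b_i}$ with $0\le b_i<q$. Then $\max(1,h(y))\ll v/q$. The same two applications of \eqref{eq:baker} now give $u\ll(v/q)\log q$ and $v\ll u(v/q)\log q$.
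\end{proof}

Next we replace the generators of $\Gamma$, together with $2\pi i$, by a single logarithm.

\begin{lemma}\label{lem:one-generator}
There are an integer $b$ with $0<b<q$ and numbers $\delta=e^{\mu}\in\Gamma$ and $y=e^{\lambda}\in K^*\setminus\{1\}$ such that
\begin{equation}\label{eq:form}
q\lambda=b\mu+\log\alpha+\log\beta,\qquad |\mu|+h(\delta)\ll q^{1-\kappa},\qquad h(y)\ll v/q.
\end{equation}
\end{lemma}
\begin{proof}
Fix logarithms $\mu_1,\dots,\mu_{g-1}$ of the $\gamma_i$, and put $\mu_g=2\pi i$. We can write
\[
\log\alpha+\log\beta=q\lambda_0+\sum_{i=1}^gb_i\mu_i
\]
with $e^{\lambda_0}\in K^*$ and $\mathbf b=(b_i)\in\Z^g$. We claim that $\mathbf b\equiv b\,\mathbf c\pmod q$ for some $0<b<q$ and some $\mathbf c\in\Z^g$ with $\max|c_i|\le q^{1-\kappa}$.

If $\mathbf b\equiv0$, take $b=1$ and $\mathbf c=0$. Otherwise the lattice $\Z\mathbf b+q\Z^g$ has index $q^{g-1}$ in $\Z^g$, and Minkowski's theorem gives a nonzero vector $\mathbf c$ of the required size in it. Its entries are smaller than $q$ in absolute value, so it is a nonzero multiple of $\mathbf b$ modulo $q$. This proves the claim.

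Put
\[
\mu=-\sum_ic_i\mu_i,\qquad\lambda=\lambda_0+\sum_i\frac{b_i-bc_i}q\,\mu_i.
\]
The identity in \eqref{eq:form} and the bounds for $\mu$ and $\delta$ follow. From $y^q=\alpha\beta\delta^b$ and Lemma~\ref{lem:sizes} we get $y\ne1$ and $h(y)\ll v/q+q^{1-\kappa}\ll v/q$.
\end{proof}

\subsection{Choice of parameters}

Let $\eta=\kappa/(200d)$, and set
\begin{gather*}
S=\lfloor q^{1-\eta}\rfloor,\qquad D_1=3\lfloor Sv/q\rfloor,\qquad R_1=\lfloor q^{2\eta-1}D_1\rfloor,\\
R_2=\lfloor D_1/u\rfloor,\qquad D_2=3R_2\lfloor\log^2q\rfloor.
\end{gather*}
By Lemma~\ref{lem:sizes},
\begin{equation}\label{eq:parameters}
R_1\gg\frac{Sq^{2\eta}}{\log^2q},\qquad R_2\gg\frac S{\log q},\qquad D_2\ll\frac{D_1\log^3q}q.
\end{equation}
For large $q$ we therefore have $S\le R_1$ and $4D_2\le R_1\le D_1$. The left-hand side of \eqref{eq:rank} is then $\gg q^\eta D_1R_2$, and the right-hand side is $\ll D_1R_2\log^2q$. So Lemma~\ref{lem:rank} applies to $b,\delta,\alpha,y$. Let $\Delta$ be a nonzero minor of order $M=2D_1D_2$ of the matrix \eqref{eq:matrix}. Note that $\log M!=O(MD_1)$.

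For every column we have
\[
0\le z_1\le2qR_1\le2q^{2\eta}D_1,\qquad0\le z_2\le qR_2\le qD_2.
\]
If $z$ is an integer with $0\le z\le AD$, where $A\ge1$, and $k<D$, then $\binom zk\le A^kD^k/k!\le(eA)^D$. Together with \eqref{eq:parameters}, this gives
\begin{equation}\label{eq:binomials}
\binom{z_1}{k_1}\binom{z_2}{k_2}\le(2eq^{2\eta})^{D_1}(eq)^{D_2}\le q^{3\eta D_1}.
\end{equation}

\subsection{Arithmetic lower bound}

\begin{lemma}\label{lem:lower}
We have $\log|\Delta|\ge-3\eta(d-1)MD_1\log q-O(MD_1)$.
\end{lemma}
\begin{proof}
The number $\Delta$ is the value at $(\delta,\alpha,y)$ of a polynomial with integer coefficients. Its partial degrees are at most $MR_1$, $MR_2$ and $MS$, and by \eqref{eq:binomials} its length is at most $M!\,q^{3\eta MD_1}$. Each of $R_1h(\delta)$, $R_2h(\alpha)$ and $Sh(y)$ is $O(D_1)$. Now apply \eqref{eq:liouville}.
\end{proof}

\subsection{Analytic upper bound}

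\begin{lemma}\label{lem:upper}
We have $\log|\Delta|\le(3\eta-\kappa/36)MD_1\log q+O(MD_1)$.
\end{lemma}
\begin{proof}
By \eqref{eq:form}, $\delta^{r_1}\alpha^{r_2}y^s=\exp(\xi_1+\xi_2+\xi_3)$, where
\[
\xi_1=\frac{z_1\mu}q,\qquad\xi_2=\frac{z_2\log\alpha}q,\qquad\xi_3=\frac{s\log\beta}q.
\]
These numbers satisfy $|\xi_1|\ll q^{2\eta-\kappa}D_1$, $|\xi_2|\le3R_2e^{-u/2}$ and $|\xi_3|\le3e^{-v/2}$.

For $i=1,2$ let $E_i=\sum_{j<D_i/3}\xi_i^j/j!$. If $|\xi|\le k/2$, the terms of index at least $k$ in the series for $e^\xi$ have sum at most $2(e|\xi|/k)^k$ in absolute value. For large $q$ this gives
\begin{align*}
|e^{\xi_1}-E_1|&\le e^{O(D_1)}q^{-(\kappa-2\eta)D_1/3},\\
|e^{\xi_2}-E_2|&\le2e^{-uD_2/6}\le2\exp\bigl(-\tfrac14D_1\log^2q\bigr).
\end{align*}
Also $|e^{\xi_3}-1|\ll\exp(-q^\eta D_1/6)$, because $v\ge q^\eta D_1/3$. Since $e^{|\xi_1|+|\xi_2|}=e^{O(D_1)}$ and $(\kappa-2\eta)/3>\kappa/4$, we obtain
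\begin{equation}\label{eq:taylor}
|E_1E_2|\le e^{O(D_1)},\qquad\bigl|\delta^{r_1}\alpha^{r_2}y^s-E_1E_2\bigr|\le q^{-\kappa D_1/4}.
\end{equation}

Write the matrix of $\Delta$ as $\mathcal A+\mathcal B$, where $\mathcal A$ is obtained by substituting $E_1E_2$ for $\delta^{r_1}\alpha^{r_2}y^s$. Each row of $\mathcal A$ lists the values of a polynomial of degree less than $4D_1/3$ in $z_1$ and less than $4D_2/3$ in $z_2$. Hence
\[
\operatorname{rank}\mathcal A\le\frac{16}9D_1D_2=\frac89M.
\]
Expand $\det(\mathcal A+\mathcal B)$ by linearity in the rows. There are $2^M$ terms, and a nonzero term takes at least $M/9$ rows from $\mathcal B$. By \eqref{eq:binomials} and \eqref{eq:taylor},
\[
|\Delta|\le2^MM!\,e^{O(MD_1)}\,q^{3\eta MD_1}\,q^{-\kappa MD_1/36}.\qedhere
\]
\end{proof}

\subsection{Comparison of the two bounds}

Combining Lemmas~\ref{lem:lower} and~\ref{lem:upper} and dividing by $MD_1\log q$ gives
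\[
\frac\kappa{36}\le3\eta d+O\Bigl(\frac1{\log q}\Bigr)=\frac{3\kappa}{200}+O\Bigl(\frac1{\log q}\Bigr).
\]
This fails once $q$ exceeds an effective constant, which proves Proposition~\ref{prop:large}.\qed

\section{Fixed exponents}\label{sec:roth}

Fix a number field $K$, an element $\gamma\in K^*$ and an integer $N\ge3$. Let
\[
\chi(X)=(1+X)^{1/N}(1-X)^{-1/N}\in\Q[[X]].
\]
If a separated pair $(T,W)$ and an element $y\in K$ satisfy \eqref{eq:relation}, then for every $\sigma$ we have
\begin{equation}\label{eq:theta}
\sigma y=\theta_\sigma\,\chi(\sigma T)\chi(\sigma W),\qquad\text{where }\theta_\sigma^N=1/\sigma\gamma.
\end{equation}

\begin{proposition}\label{prop:fixed}
There is a constant $C=C(K,\gamma,N)$ such that \eqref{eq:relation} has no solution in which $(T,W)$ is $C$-separated and one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $N\ge5$;
\item $W=-T^m$ for some positive integer $m$;
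\item $\gamma=1$, and the $\theta_\sigma$ all have the same order $\nu$, where $\varphi(\nu)<N/2$.
\end{enumerate}
In case \textup{(c)}, the constant $C$ is effective.
\end{proposition}

Here $\varphi$ is Euler's function. We shall use two elementary facts.

First, for $|j|<N$, the number $\binom{j/N}k$ has absolute value at most $1$, and its denominator divides $N^{2k}$. For $0\le j<N$, the coefficient of $X^k$ in $\chi^j$ is therefore at most $2^k$ in absolute value and has denominator dividing $N^{2k}$.

Second, let $X_i,Z_i$ be independent variables for $1\le i\le t$, and let $c\in\CC^*$. Any choice of $N$-th roots $Y_i$ of $c\,\psi(X_i)\psi(Z_i)$ generates an extension of degree $N^t$ of $\CC(X_1,Z_1,\dots,X_t,Z_t)$. This follows from Eisenstein's criterion at the primes $1+X_i$, taken one after another. Consequently,
\begin{equation}\label{eq:independent}
\text{the products }\textstyle\prod_iY_i^{j_i}\text{ with }0\le j_i<N\text{ are linearly independent over this field.}
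\end{equation}

\subsection{Choice of parameters}

In cases (a) and (c), let $\mathcal R=[0,1]^2$ and $A=2$. In case (b), let $\mathcal R$ be the triangle with vertices $(0,0)$, $(1,0)$, $(0,1)$, and let $A=1$. In each case $\mathcal R$ has area $A/2$. Put $\tau=\sqrt{NA}$.

In cases (a) and (b), take $\varepsilon=1/40$. Since $\frac23\sqrt{10}>2.1$ and $\frac23\sqrt3>1.1$, we have
\begin{equation}\label{eq:margin}
\tfrac23\tau>A+4\varepsilon.
\end{equation}
Let $\Theta$ be the set of all $N$-th roots of the numbers $1/\sigma\gamma$, and let $E=\Q(\Theta)$. Fix an integer $t\geq1$ such that
\begin{equation}\label{eq:t}
\frac{\tau^2}{t\varepsilon^2}\le\frac1{2\,\#\Theta\,[E:\Q]}.
\end{equation}
In case (c), take $t=1$, and choose $0<\varepsilon\le1/40$ with $2\varphi(\nu)(1+\varepsilon)^2<N$.

Let $C$ be large. We shall show that there cannot be $t$ solutions $(T_i,W_i,y_i)$ of \eqref{eq:relation}, all falling under the case considered, such that:
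\begin{itemize}
\item each pair $(T_i,W_i)$ is $C$-separated, with heights $u_i$ and $v_i$;
\item $u_{i+1}\ge Cv_i$ for $i<t$;
\item the family $(\theta_\sigma)_\sigma$ does not depend on $i$.
\end{itemize}
This proves the proposition. Indeed, in cases (a) and (b), solutions for arbitrarily large $C$ would supply such a system, because $\Theta$ is finite. In case (c), a single solution is such a system.

Suppose that the system exists. Let $H$ be a large real number, and put $r_i=H/u_i$ and $s_i=H/v_i$. All of these are at most $r_1$, and $r_1\le H/C$. Implied constants depend only on $K$, $\gamma$ and $N$. The symbol $o(1)$ refers to $H\to\infty$ with the solutions fixed.

Give $X_i$ the weight $1/r_i$ and $Z_i$ the weight $1/s_i$. For a power series in these variables, let $\ord$ be the least weight of a monomial that occurs in it. Let $\mathcal V_i$ be the space spanned by the monomials
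\[
X_i^aZ_i^bY_i^j\qquad\text{with}\quad(a/r_i,b/s_i)\in\mathcal R,\quad0\le j<N.
\]
Its dimension is $n_i=(\tau^2/2+o(1))r_is_i$. Let $\mathcal V=\mathcal V_1\otimes\dots\otimes\mathcal V_t$. For $F\in\mathcal V$, write $F^\theta$ for the power series obtained by substituting $Y_i=\theta\chi(X_i)\chi(Z_i)$ for all $i$. By \eqref{eq:independent}, the map $F\mapsto F^\theta$ is injective for $\theta\neq0$.

\subsection{The auxiliary polynomial}

\begin{lemma}\label{lem:auxiliary}
For large $H$, there is a nonzero $F\in\mathcal V$ with integer coefficients and length $e^{O(r_1)}$ such that
\begin{equation}\label{eq:order}
\ord F^{\theta_\sigma}\ge t(A+2\varepsilon)\qquad\text{for every }\sigma.
\end{equation}
\end{lemma}
\begin{proof}
For a given $\theta$, the condition $\ord F^\theta\ge t(A+2\varepsilon)$ is a system of linear equations in the coefficients of $F$, one for each monomial of smaller weight. Such a monomial has total degree $O(r_1)$. By the bounds for the coefficients of $\chi^j$, each equation is equivalent, for rational unknowns, to $[\Q(\theta):\Q]$ equations with integer coefficients of size $e^{O(r_1)}$.

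We show that the total number of equations needed is at most $(1-c)\dim\mathcal V$, where $c\gg1$. As $\log\dim\mathcal V=O(r_1)$, Siegel's lemma then provides $F$.

In case (c), the $\theta_\sigma$ are conjugate over $\Q$, so it is enough to treat one of them. There are $(2\varphi(\nu)(1+\varepsilon)^2+o(1))r_1s_1$ equations in $(N+o(1))r_1s_1$ unknowns, and our choice of $\varepsilon$ gives the claim.

In cases (a) and (b), fix $\theta\in\Theta$ and extend scalars to $E$. Order the monomials in $X_i,Z_i$ by weight, breaking ties arbitrarily. By Gaussian elimination, $\mathcal V_i$ has a basis $F_{i,1},\dots,F_{i,n_i}$ such that the lowest monomials of the series $F_{i,j}^\theta$ are strictly increasing in $j$. The number of monomials of weight at most $w$ does not exceed $\frac12r_is_i(w+1/r_i+1/s_i)^2$. Therefore
\[
\ord F_{i,j}^\theta\ge\sqrt{\frac{2j}{r_is_i}}-o(1)\ge\tau\sqrt{j/n_i}-o(1),
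\]
uniformly in $j$. For large $H$, the basis element $\prod_iF_{i,j_i}$ of $\mathcal V$ thus satisfies our condition as soon as
\begin{equation}\label{eq:good}
\sum_{i=1}^t\tau\sqrt{j_i/n_i}\ge t(A+3\varepsilon).
\end{equation}

Choose the $j_i\in\{1,\dots,n_i\}$ independently and uniformly at random. Each summand in \eqref{eq:good} lies in $[0,\tau]$ and has mean at least $2\tau/3$. By \eqref{eq:margin} and Chebyshev's inequality, \eqref{eq:good} fails with probability at most $\tau^2/(t\varepsilon^2)$. So the system attached to $\theta$ has rank at most $\tau^2\dim\mathcal V/(t\varepsilon^2)$ over $E$.

For each $\theta\in\Theta$, keep a maximal independent subset of the original equations. By \eqref{eq:t}, this leaves at most $\frac12\dim\mathcal V$ equations over $\Z$.
\end{proof}

\subsection{Nonvanishing}

Let $\xi=(T_1,W_1,\dots,T_t,W_t)$. Let $\tilde y_i\in K[[X_i-T_i,Z_i-W_i]]$ be the $N$-th root of $\gamma^{-1}\psi(X_i)\psi(Z_i)$ with constant term $y_i$. Let $f$ be the power series at $\xi$ obtained from $F$ by substituting $Y_i=\tilde y_i$ for all $i$.

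\begin{lemma}\label{lem:nonvanishing}
There is an effective quantity $\iota=\iota(C)$, tending to $0$ as $C\to\infty$, with the following property. For large $H$ there is a divided derivative
\[
\partial=\prod_i\frac{\partial_{X_i}^{k_i}\partial_{Z_i}^{l_i}}{k_i!\,l_i!}\qquad\text{with}\quad\sum_i\Bigl(\frac{k_i}{r_i}+\frac{l_i}{s_i}\Bigr)\le\iota
\]
such that $\partial f(\xi)\ne0$.
\end{lemma}
\begin{proof}
Take the product of the $N^t$ polynomials obtained from $F$ by multiplying the $Y_i$ by $N$-th roots of unity. It is a polynomial over $\Z$ in the $X_i$, $Z_i$ and $Y_i^N$, of degree less than $N^t$ in each $Y_i^N$. Substitute $Y_i^N=\gamma^{-1}\psi(X_i)\psi(Z_i)$, and multiply by $\prod_i((1-X_i)(1-Z_i))^{N^t}$.

The result is a polynomial $G$ over $K$ with $h(G)=O(r_1)$, and $G\ne0$ by \eqref{eq:independent}. In the ring of power series at $\xi$ it is a multiple of $f$, so its index is at least that of $f$. For large $H$, its degrees in $X_i$ and $Z_i$ are at most
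\[
d_{2i-1}=\lfloor2N^tr_i\rfloor\qquad\text{and}\qquad d_{2i}=\lfloor2N^ts_i\rfloor.
\]

We have $d_{j+1}/d_j\le2/C$, $d_jh(\xi_j)\ge H$, and $h(G)+8td_1=O(H/C)$. Hence Lemma~\ref{lem:roth} applies with $k=2t$ and $\varsigma=c/C$, where $c=O(1)$. Passing from the weights $d_j$ to the weights $r_i,s_i$ multiplies the index by at most $2N^t$. We may therefore take $\iota=8tN^t(c/C)^{1/2^{2t-1}}$.
\end{proof}

\subsection{The product formula}

Assume that $C$ is large enough for $\iota\le1$, so that $\sum(k_i+l_i)\le r_1$. We estimate the number
\[
\Xi=\partial f(\xi)\prod_i\bigl(N^2(1-T_i^2)\bigr)^{k_i}\bigl(N^2(1-W_i^2)\bigr)^{l_i}\in K^*
\]
at all places of $K$.

\begin{lemma}\label{lem:infinite}
For every $\sigma$ we have
\[
\log|\sigma\Xi|\le-(1-4/C)\bigl(t(A+2\varepsilon)-\iota\bigr)H+O(H/C).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:theta}, applying $\sigma$ to $\tilde y_i$ gives the Taylor series of $\theta_\sigma\chi(X_i)\chi(Z_i)$ at $(\sigma T_i,\sigma W_i)$. Thus $\sigma(\partial f(\xi))=\partial F^{\theta_\sigma}(\sigma\xi)$.

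A monomial of total degree $n$ has coefficient at most $2^ne^{O(r_1)}$ in $F^{\theta_\sigma}$, hence at most $4^ne^{O(r_1)}$ in $\partial F^{\theta_\sigma}$. By \eqref{eq:order}, only monomials of weight $w\ge t(A+2\varepsilon)-\iota$ occur in the latter series. Since $u_i,v_i\ge C$ and $\log8<3$, we have
\[
8|\sigma T_i|\le e^{-(1-4/C)u_i},\qquad8|\sigma W_i|\le e^{-(1-4/C)v_i}.
\]
So a monomial of degree $n$ and weight $w$ has absolute value at most $8^{-n}e^{-(1-4/C)wH}$ at $\sigma\xi$. The sum of $2^{-n}$ over all monomials is $4^t$. The remaining factor of $\sigma\Xi$ is at most $(2N^2)^{r_1}$, and $r_1\le H/C$.
\end{proof}

Normalise the absolute values $\|\cdot\|_{\mathfrak p}$ at the finite places as in the definition of the height. The product formula then reads
\[
\frac1{[K:\Q]}\sum_\sigma\log|\sigma\Xi|+\sum_{\mathfrak p}\log\|\Xi\|_{\mathfrak p}=0.
\]

\begin{lemma}\label{lem:finite}
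We have $\sum_{\mathfrak p}\log\|\Xi\|_{\mathfrak p}\le(tA+2\iota)H+N\sum_ih(y_i)$.
\end{lemma}
\begin{proof}
The series $\tilde y_i^{\,j}$ is the product of $y_i^j$, of
\[
\Bigl(1+\frac{X_i-T_i}{1+T_i}\Bigr)^{j/N}\Bigl(1-\frac{X_i-T_i}{1-T_i}\Bigr)^{-j/N},
\]
and of the analogous series in $Z_i-W_i$. In the displayed series, any coefficient of order at most $k_i$, once multiplied by $(N^2(1-T_i^2))^{k_i}$, is a polynomial over $\Z$ in $T_i$ of degree at most $2k_i$. By Leibniz's rule, $\Xi$ is therefore a $\Z$-linear combination of products
\[
\prod_iT_i^{a_i}W_i^{b_i}\cdot T_i^{a_i'}W_i^{b_i'}\cdot y_i^{j_i}
\]
with nonnegative exponents, where $(a_i/r_i,b_i/s_i)\in\mathcal R$, $a_i'\le2k_i$, $b_i'\le2l_i$ and $j_i<N$.

Apply the ultrametric inequality and sum over $\mathfrak p$. The factors $y_i^{j_i}$ contribute at most $N\sum h(y_i)$. The factors $T_i^{a_i'}W_i^{b_i'}$ contribute at most $2\sum(k_iu_i+l_iv_i)\le2\iota H$.

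It remains to see that each factor $T_i^{a_i}W_i^{b_i}$ contributes at most $AH$. In cases (a) and (c), it contributes at most $r_iu_i+s_iv_i=2H$. In case (b), we have $W_i=-T_i^{m_i}$ and $r_i=m_is_i$. The factor is then $\pm T_i^{a_i+m_ib_i}$ with $a_i+m_ib_i\le r_i$, so it contributes at most $r_iu_i=H$.
\end{proof}

Insert Lemmas~\ref{lem:infinite} and~\ref{lem:finite} into the product formula, divide by $H$, and let $H\to\infty$. We obtain
\[
(1-4/C)\bigl(t(A+2\varepsilon)-\iota\bigr)\le tA+2\iota+O(1/C).
\]
As $C\to\infty$, the left-hand side tends to $tA+2t\varepsilon$ and the right-hand side to $tA$. So the inequality fails once $C$ exceeds an effective constant. This proves Proposition~\ref{prop:fixed}.\qed

\section{Applications}\label{sec:applications}

\subsection{Lucas sequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:PSS}, it is enough to bound $P$. By Lemma~\ref{lem:bounded-m}, it is then enough to exclude the solutions in which $P$ and $m$ are both large. For these, $U_n$ and $U_m$ are positive, and the pair $(T,W)$ of Lemma~\ref{lem:lucas} is $C$-separated for any prescribed $C$. These reductions are effective.

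\emph{The exponent $2$.} By Theorem~\ref{thm:squares}, $P$ and $Q$ are not both odd. Hence $U_m$ is odd, and Lemma~\ref{lem:odd} gives $U_m=w^2$ with $w>0$. Then
\[
\psi(T)\psi(W)=(L_+/w)^4.
\]
With $m=2j+1$, we have $U_j/U_{j+1}=O(1/P)$ and $w^2=U_{j+1}^2-QU_j^2$. So $\sigma(L_+/w)=1+O(1/P)$ for every $\sigma$. For large $P$, the fourth roots of unity $\theta_\sigma$ in \eqref{eq:theta} are thus all equal to $1$. Proposition~\ref{prop:fixed}(c), with $N=4$ and $\nu=1$, excludes this case effectively.

\emph{Odd exponents.} By Lemma~\ref{lem:lucas} and \eqref{eq:descent},
\[
\psi(T)\psi(W)\in\Gamma\,(K^*)^{2q}.
\]
Proposition~\ref{prop:large} gives $q\le q_0$, with $q_0$ effective. For each such $q$ we obtain \eqref{eq:relation} with $N=2q\ge6$, where $\gamma$ belongs to a fixed finite set of representatives of $\Gamma/\Gamma^{2q}$. Proposition~\ref{prop:fixed}(a) excludes these finitely many possibilities. This proves finiteness.

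\emph{Effectivity for $Q=\pm1$.} Only the use of Proposition~\ref{prop:fixed}(a) was ineffective, so let $q\le q_0$ be odd.

Suppose that $U_m$ is even, so that $m=3k$. By \eqref{eq:identities}, a prime dividing both $U_k$ and $V_k^2-Q^k$ equals $3$. By Lemma~\ref{lem:odd}, the number $V_k^2-Q^k=V_k^2\mp1$ is then a $q$-th power up to powers of $2$ and $3$. Theorem~\ref{thm:super} bounds $V_k$, and hence $P$, effectively.

Suppose that $U_m$ is odd. Then $L_+$ and $L_-$ are coprime elements of $\Z$ or $\Z[i]$ whose product is a $q$-th power. All units of these rings are $q$-th powers, so $L_+$ and $L_-$ are $q$-th powers. Thus \eqref{eq:relation} holds with $\gamma=1$ and $N=2q$. There is either a single $\theta_\sigma$ or a pair of complex conjugate ones. Their common order $\nu$ divides $2q$, so $\varphi(\nu)\le q-1<N/2$. Proposition~\ref{prop:fixed}(c) completes the proof.
\end{proof}

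\begin{proof}[Proof of Corollary~\ref{cor:pell}]
If $X^2-DY^2=-1$ is soluble, its positive solutions are given by $X_k+Y_k\sqrt D=(X_1+Y_1\sqrt D)^k$ with $k\geq1$ odd, and $Y_k=Y_1U_k(2X_1,-1)$. Suppose that $Y_k$ and $Y_l$ are $q$-th powers with $k<l$, and let $g=\gcd(k,l)$. Then $Y_g=\gcd(Y_k,Y_l)$ is a $q$-th power, and so is
\[
Y_l/Y_g=U_{l/g}(2X_g,-1)>1.
\]
Since $l/g\ge3$, Theorem~\ref{thm:main} bounds $X_g$ and $q$ effectively. Finally, $D\le X_g^2+1$.
\end{proof}

\subsection{The Nagell--Ljunggren equation}

\begin{proof}[Proof of Theorem~\ref{thm:NL}]
By Theorem~\ref{thm:squares}, we may assume that $q$ is an odd prime. The pair $(x+1,x)$ is admissible, so each $x$ gives finitely many solutions by Theorem~\ref{thm:PSS}. By Lemma~\ref{lem:bounded-m}, we may then assume that $|x|$ and $m$ are both large.

Lemma~\ref{lem:repunit} and \eqref{eq:descent} give a pair $(T,W)$ in $K=\Q(\sqrt a)$ which is $C$-separated for any prescribed $C$ and satisfies
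\[
W=-T^m,\qquad\psi(T)\psi(W)\in\Gamma\,(K^*)^q.
\]
Proposition~\ref{prop:large} bounds $q$. For each remaining $q$ and each class in $\Gamma/\Gamma^q$, Proposition~\ref{prop:fixed}(b) with $N=q\ge3$ gives a contradiction.
\end{proof}

\end{document}
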